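\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}[1]{\mathbb{E}[#1]}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\CRT}{\mathcal{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\ce}{\mathsf{c}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\convdis}{\xrightarrow{\ d\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Scaling limits of self-avoiding surfaces in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

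\begin{document}

\begin{abstract}
Self-avoiding surfaces made of unit squares of $\Z^d$ have been expected since the 1980s to behave like branched polymers. We prove this for closed surfaces of genus zero in all sufficiently high dimensions. The number of such surfaces with area $n$ is asymptotic to $C\mu^n n^{-5/2}$, and their radius of gyration has order $n^{1/4}$. After rescaling, the uniform surface converges to the continuum random tree and its area measure converges to the integrated super-Brownian excursion. The proof encodes a surface as a tree decorated with prime surfaces, bounds the number of primes by means of arrangements of closed curves, and applies a lace expansion to the decorated tree.
\end{abstract}
\maketitle

\section{Introduction and main results}

Aldous' continuum random tree (CRT) \cite{Al1} and the mass distribution of its Brownian embedding into $\R^d$, the integrated super-Brownian excursion (ISE) \cite{Al2}, describe the shape of many large branching structures. In statistical mechanics they are the mean-field limits of branched polymers. The standard model of a branched polymer is the uniform lattice tree, whose critical exponents in high dimensions were determined by Hara and Slade:

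\begin{theorem}[\cite{HS1,HS2}]
If $d$ is sufficiently large, then there are constants $C,D,\lambda>0$ such that the number of subtrees of $\Z^d$ with $n$ edges, counted up to translation, is asymptotic to $C\lambda^n n^{-5/2}$, and their mean square radius of gyration is asymptotic to $Dn^{1/2}$.
\end{theorem}

Convergence of these trees to the ISE was obtained by Derbez and Slade \cite{DS}.

A long-standing prediction places \emph{self-avoiding surfaces} in the same universality class, although they are two-dimensional by definition. Closed surfaces of plaquettes arise in the strong coupling expansion of lattice gauge theories and as a model for vesicles. Drouffe, Parisi and Sourlas \cite{DPS} argued in 1979 that in large dimension this expansion is dominated by boundaries of trees of cubes. Durhuus, Fr\"ohlich and Jonsson \cite{DFJ1} proved that the number of self-avoiding surfaces with a given boundary has an exponential growth rate. After some initial controversy, simulations in $\Z^3$ supported the branched polymer exponents, see \cite{SG,GE,OC,St}. For surfaces that may intersect themselves, an argument for the collapse to trees was given in \cite{DFJ2}. It rests on an exact factorization at short loops, which self-avoidance destroys. To our knowledge, no critical exponent of closed self-avoiding surfaces has been determined rigorously in any dimension. We confirm the prediction in all sufficiently high dimensions, both for the exponents and for the scaling limit.

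A \emph{plaquette} is a closed unit square with vertices in $\Z^d$. We write $V(p)$ for the vertex set of a plaquette $p$ and $\ce(p)$ for its centre. A \emph{surface} is a finite set $S$ of plaquettes, called its \emph{faces}, whose union is homeomorphic to the $2$-sphere. Its vertex set is $V(S)$, and its \emph{area} $|S|$ is always even. Its squared radius of gyration is
\[
\mathrm{R}(S)^2=\frac{1}{2|S|^2}\sum_{p,q\in S}|\ce(p)-\ce(q)|^2.
\]
Let $s_n$ be the number of surfaces with area $n$ up to translation, and let $\bS_n$ be drawn uniformly among them. All limits in $n$ are taken along even integers.

\begin{theorem}
\label{te:count}
There is a $d_0$ such that for every $d\ge d_0$ there are constants $\mu_d,C_d,D_d>0$ with
\[
s_n\sim C_d\,\mu_d^n\,n^{-5/2}\qquad\text{and}\qquad \Ex{\mathrm{R}(\bS_n)^2}\sim D_d\,n^{1/2}.
\]
Moreover, $\mu_d^4\sim \frac{3125}{128}\,d$ as $d\to\infty$.
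\end{theorem}

The constant $3125/128$ is the one found in \cite{DPS}. The next result describes the intrinsic and the extrinsic geometry. Let $d_{\bS_n}$ denote the graph distance on $V(\bS_n)$ along the edges of the surface.

\begin{theorem}
\label{te:limit}
For every $d\ge d_0$ there are constants $\kappa,\kappa'>0$ such that
\[
(V(\bS_n),\kappa n^{-1/2}d_{\bS_n})\convdis(\CRT,d_\CRT)
\]
in the Gromov--Hausdorff sense, where $\CRT$ is the CRT. If $q_1$ is a uniform face of $\bS_n$, then
\[
\frac1n\sum_{q\in\bS_n}\delta_{\kappa' n^{-1/4}(\ce(q)-\ce(q_1))}\convdis \mathrm{ISE}
\]
with respect to the weak topology on probability measures on $\R^d$.
\end{theorem}

By analogy with lattice trees, one expects the same exponents and limits for all $d>8$. Our method is perturbative and does not reach this threshold, and we do not compute $d_0$.

In Section~\ref{sec:bij} we cut a surface along its separating $4$-cycles and obtain a tree decorated with prime surfaces. The main new difficulty is that there are arbitrarily large primes whose weight, compared to a tree of cubes of the same area, loses only a fixed power of $d$. Power counting therefore does not dispose of them. Lemma~\ref{le:primes} shows that their series converges when $2dx^4<1/4$, where $x$ is the weight of a face. The critical point turns out to correspond to $2dx^4\approx 1/5$, so this suffices.

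In Section~\ref{sec:lace} we treat the avoidance between different primes by the lace expansion of Brydges and Spencer \cite{BS}, in its inclusion--exclusion form \cite{MS}. The bootstrap argument, the use of a second expansion and the passage to several marked points follow the strategy of \cite{HS1,HS2,DS}. The theorems are proved in Section~\ref{sec:proofs}. There we compare distances with heights in the tree of blocks, as Stufler \cite{Stu} does for outerplanar maps, and we follow geodesics by a finite Markov chain, as Curien, Haas and Kortchemski \cite{CHK} do for dissections.

\subsection{Remarks on the CRT and the ISE}
\label{sec:crt}
We let $\CRT$ be coded by twice the normalized Brownian excursion. For $k\ge3$, let $\CRT_k$ be the subtree spanned by the root and $k-1$ independent points drawn from the mass measure. By \cite{Al1}, the trees $\CRT_k$ converge almost surely to $\CRT$ in the Hausdorff metric, and the shape of $\CRT_k$ is uniform among the binary trees with $k$ labelled leaves. Given the shape, the $r=2k-3$ edge lengths $(l_e)$ have a density proportional to $s\exp(-s^2/2)$, with $s=\sum_e l_e$. Dirichlet's integral and the duplication formula give, for complex numbers $a_e$,
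\begin{equation}
\label{eq:crt}
\mathbb{E}\Big[\exp\Big(\sqrt2\sum_e a_el_e\Big)\Big]=\sum_{(j_e)\in\mathbb{N}_0^r}\frac{\Gamma(r/2)}{\Gamma((r+\sum_e j_e)/2)}\prod_e a_e^{j_e}.
\end{equation}
The ISE is the image of the mass measure under a standard $\R^d$-valued Brownian motion indexed by $\CRT$ and started from $0$ at the root.

\section{A bijection between surfaces and decorated trees}
\label{sec:bij}

\subsection{Necks and clusters}
A \emph{neck} of a surface $S$ is a plaquette $p\notin S$ whose four edges are edges of $S$. Its boundary cuts $S$ into two discs. Adding $p$ to each of them yields smaller surfaces $S_1,S_2$ with $|S|-2=(|S_1|-2)+(|S_2|-2)$. Two distinct plaquettes meet in at most an edge, so the boundary of any other neck lies in one of the discs. Hence the necks of $S$ other than $p$ are precisely the necks of $S_1$ and $S_2$. A surface without necks is called \emph{prime}. Examples are the boundary of a unit $3$-cube, which we call a \emph{cube}, and the boundary of a $2\times2\times1$ cuboid, which we call a \emph{box}.

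A \emph{cluster} is a finite tree $T$ whose nodes, called \emph{blocks}, are decorated with prime surfaces. Each edge is decorated with a common face of its two blocks, again called a neck, and the necks at any given block are distinct. The remaining faces of the blocks are \emph{free}. The \emph{size} of $T$ is $\|T\|=\sum_B(|B|-2)$, so that there are $\|T\|+2$ free faces. Two distinct blocks $B,B'$ \emph{clash} if
\[
(V(B)\setminus V(p))\cap(V(B')\setminus V(p'))\neq\emptyset,
\]
where $p$ and $p'$ are the first and the last neck on the path from $B$ to $B'$. This depends only on that path. In particular, subtrees of clash-free clusters are clash-free.

\begin{lemma}
\label{le:bij}
Cutting along all necks is a bijection between surfaces with area $n$ and clash-free clusters with size $n-2$.
\end{lemma}

\begin{proof}
Given a cluster, glue disjoint copies of its blocks along the necks and remove the interiors of the necks. This yields an abstract quadrangulation of the sphere with a cellular map to $\Z^d$. The copies of a point $x\in\Z^d$ in two blocks are identified if and only if $x$ lies on all necks between them. So a clash produces two distinct vertices with the same image. Conversely, two blocks at minimal distance that carry non-identified copies of $x$ clash.

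If there is no clash, then an edge occurring in two blocks lies on all necks between them, and a plaquette occurring in two blocks is the neck that joins them. Hence the map is an embedding and its image is a surface. By the discussion above and induction, the necks of this surface are those of the cluster. Thus gluing and cutting are mutually inverse.
\end{proof}

\subsection{The number of prime surfaces}
The symmetries of $\Z^d$ act transitively on plaquettes, so the following sum does not depend on $p$.

\begin{lemma}
\label{le:primes}
Fix $0<\lambda<1/4$ and set $x=(\lambda/(2d))^{1/4}$. The sum of $x^{|B|-2}$ over all prime surfaces $B\ni p$ other than cubes tends to zero as $d\to\infty$.
\end{lemma}

\begin{proof}
Let $B$ be such a prime, with area $n$. Joining the midpoints of opposite edges in each face produces closed curves, which we call \emph{zones}. Let $m$ be their number. All edges met by a zone are parallel. Hence each zone is a simple curve, and each face contains one crossing of two different zones. The union of the zones is the dual map of $B$, so it is connected. If we orient the edges met by a zone $\gamma$ from one side of $\gamma$ to the other, they all give the same unit vector $v(\gamma)$. A given arrangement of zones, considered up to homeomorphism, therefore arises from at most $8n(2d)^{m-2}$ surfaces containing $p$. We need two further properties.
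\begin{enumerate}
\item[(Z1)] \emph{Each zone has at least $6$ crossings.} The number is even, and it is not $2$. A zone with $4$ crossings runs through four faces of a cube. The other two faces of this cube are not necks, so they belong to $B$, and $B$ is the cube.
\item[(Z2)] \emph{If an arc of a zone contains some but not all of its crossings, then some zone crosses the arc an odd number of times.} Indeed, passing a crossing with $\gamma$ translates the current edge by $\pm v(\gamma)$, and these signs alternate. If all numbers were even, two distinct edges of $B$ would coincide in $\Z^d$.
\end{enumerate}

\emph{Ordering the zones.} We construct an ordering $\gamma_1,\dots,\gamma_m$ such that $\gamma_2$ crosses $\gamma_1$ and each later zone crosses at least two earlier ones. By induction, for $j\ge2$ the union of $\gamma_1,\dots,\gamma_j$ then stays connected when any one of these zones is omitted. Let $r_i$ be the number of crossings of $\gamma_i$ with earlier zones. It is even, and $r_i\ge4$ for $i\ge3$.

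Suppose that $\gamma_1,\dots,\gamma_{i-1}$ have been chosen, with $3\le i\le m$. One of them, say $b$, is crossed by a zone that has not been chosen. We take $b=\gamma_{i-1}$ if possible. The chosen zones cut $b$ into arcs, and we pick an arc $\alpha$ with a crossing in its interior. By (Z2), some zone $\gamma_i$ crosses the interior of $\alpha$ an odd number of times, and hence separates the ends of $\alpha$. These ends lie on the connected union of the chosen zones other than $b$. So $\gamma_i$ crosses a second earlier zone, as required.

Suppose now that $i\ge4$ and $r_{i-1}=4$. By (Z1) we have $b=\gamma_{i-1}$. It crosses two earlier zones $a,a'$, in the cyclic order $aa'aa'$ or $aaa'a'$. In the second case we choose for $\alpha$ the arc between the two crossings with $a$, which is permitted by (Z2). If also $r_i=4$, we call $i$ \emph{regular}. Then $\gamma_i$ crosses $b$ exactly twice, in different arcs. In both cases it separates the two points of $a\cap b$, after exchanging the names of $a$ and $a'$ if necessary. So $\gamma_i$ crosses $a$ and $b$ twice each, and no other earlier zone. The union of the remaining earlier zones is connected and lies on one side of $\gamma_i$. The other side contains only an arc of $a$ and an arc of $b$, which cross once. Thus, in the arrangement of $\gamma_1,\dots,\gamma_i$, \emph{a regular zone $\gamma_i$ is a small circle around one of the four crossings of $\gamma_{i-1}$ with earlier zones.}

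Let $M$ be the number of regular indices. The crossings of non-regular zones with earlier zones will be called \emph{sites}. Their number is $N=n-4M$. Set
\[
k=n-4m+6=(r_2-2)+\sum_{i\ge3}(r_i-4).
\]
We have $k\ge2$, since $r_m\ge6$. At most $k/2$ indices $i\ge3$ satisfy $r_i>4$, so at most $k$ indices $i\ge4$ are non-regular. Hence $N\le 6+5k\le8k$, and
\begin{equation}
\label{eq:power}
(2d)^{m-2}x^{n-2}=\lambda^{m-2}x^k\le\lambda^Mx^{N/8}.
\end{equation}

\emph{Counting the arrangements.} Orient the zones and draw them in order. A maximal run of regular zones replaces a single site $v$ by a \emph{tangle} with four legs. If the run has length $M_v$, then there are at most $4^{M_v}$ possible tangles, and each has $8M_v$ inner edges. Any other site counts as a tangle with $M_v=0$. We call the following curves \emph{strands}: the zone $\gamma_1$, opened at some point, and for each site $v$ the inner edges of its tangle and the arc of its later zone that leads to the next site of that zone. Each strand is taken as it is when first drawn. There are $8M+N+1$ strands, and every site is inserted into a strand that already exists.

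Record the ordered list of sites inserted into each strand. For each site, record its tangle and the side on which its outgoing arc leaves. Exploring this tree-like structure in breadth-first order from $\gamma_1$, we see that there are at most $4^M2^N\binom{8M+2N}{N}^2$ possibilities. Here one binomial coefficient accounts for the lengths of the lists and the other for the numbers $M_v$. These data determine the connected plane map that is obtained from the arrangement by cutting each of the $N$ outgoing arcs just before its end. The $2N$ loose ends must be rejoined without crossings inside the faces of this map, which can be done in at most $4^N$ ways.

Fix $\delta>0$ with $4\lambda(1+\delta)^{16}<1$ and use $\binom jN\le(1+\delta)^j\delta^{-N}$. By \eqref{eq:power}, the sum in the lemma is at most
\[
\sum_{N\ge1}\sum_{M\ge0}8(N+4M)\big(4\lambda(1+\delta)^{16}\big)^M\big(8(1+\delta)^4\delta^{-2}x^{1/8}\big)^N.
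\]
This tends to zero with $x$.
\end{proof}

\section{A lace expansion for decorated trees}
\label{sec:lace}

From now on $d$ is large. In this section $C$ denotes absolute constants. Throughout, $\eps$ denotes positive quantities that depend only on $d$ and tend to zero as $d\to\infty$. Both may change from line to line. Sums over $B$ range over primes.

\subsection{Generating series}
We give a cluster $T$ the weight $z^{\|T\|}$. A \emph{branch} at $p$ is either empty or a surface with face $p$. A \emph{chain} from $p$ to $q$ is a cluster with two distinct distinguished free faces, its \emph{entry} $p$ and its \emph{exit} $q$. We also allow the empty chain from $p$ to $p$. The blocks on the path from the entry to the exit form the \emph{spine}, and $\ell$ denotes the sum of their areas. A chain whose spine is a single block is a \emph{bead}. Chains are concatenated by turning the exit of one and the entry of the next into a neck. Every chain factors uniquely into beads.

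Let $u(z)$ be the total weight of branches at $p$, and let $G(p,q)$ be the total weight of clash-free chains from $p$ to $q$. The kernel $G$ is symmetric. We set
\[
y=zu=z+\sum_{S\ni p}z^{|S|-1},\qquad \chi=\sum_qG(p,q)=y'.
\]
These series have a radius of convergence $z_c>0$, because the number of connected sets of $n$ plaquettes containing $p$ is exponentially bounded.

The Fourier transform of a translation invariant kernel $A$ is the matrix $\hat A(k)$, $k\in[-\pi,\pi]^d$, indexed by the $\binom d2$ orientations of plaquettes. Its $(i,j)$ entry is the sum of $A(p,q)e^{\mathrm{i}k\cdot(\ce(q)-\ce(p))}$ over all $q$ with orientation $j$, for a fixed $p$ with orientation $i$. We write $\|\cdot\|_2$ for the Euclidean norm and the corresponding operator norm, and $dk$ for normalized Lebesgue measure. For $0\le z<z_c$ consider the hypothesis
\begin{equation}
\tag{H}
2dy^4\le0.22\qquad\text{and}\qquad\int\|\hat G(k)\|_2^{36}\,dk\le C_0,
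\end{equation}
where $C_0$ is an absolute constant chosen in the proof of Lemma~\ref{le:boot}. Set $w(B)=(0.23/(2d))^{(|B|-2)/4}$. By (H) and Lemma~\ref{le:primes} with $\lambda=0.24$,
\begin{equation}
\label{eq:w}
|B|^{10}y^{|B|-2}\le Cw(B),\qquad\sum_{B\ni p\text{ not a cube}}|B|^{10}w(B)\le\eps.
\end{equation}
There are $2(d-2)$ cubes with face $p$. Removing the first block of a branch gives $y\le z+\sum_{B\ni p}y^{|B|-1}\le z+y/2$. Hence (H) implies $u\le2$.

For plaquettes $p,q$ and points $x\in\Z^d$ define
\[
K(p,q)=\sum_{B\ni p,q}w(B),\qquad W(p,x)=\sum_{B\ni p}w(B)\one_{\{x\in V(B)\setminus V(p)\}},\qquad L_a=(GK)^aGW.
\]

\begin{lemma}
\label{le:l2}
Under \textup{(H)} we have $\sum_xL_a(p,x)^2\le\eps$ for $0\le a\le8$.
\end{lemma}

\begin{proof}
The kernel $K$ is symmetric with row sums at most $C$, so $\|\hat K\|_2\le C$. Define the vector $\hat W(k)$ in the same way as $\hat A(k)$, and set $g(k)=\binom d2^{-1}\|\hat W(k)\|_2^2$. We have $\sum_xW(p,x)\le C$. Also $W(p,x)\le\eps$, as a point outside $p$ lies on at most one cube with face $p$. Hence $g\le C$ and, by Parseval's identity, $\int g\,dk\le\eps$. The sum in the lemma does not depend on $p$. Averaging over orientations bounds it by
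\[
C\int\|\hat G\|_2^{2a+2}g\,dk\le C\Big(\int\|\hat G\|_2^{4a+4}\,dk\Big)^{1/2}\Big(\int g^2\,dk\Big)^{1/2}\le\eps.\qedhere
\]
\end{proof}

\subsection{A diagrammatic estimate}
One estimate will cover all error terms of both expansions. Consider a cluster $T$ with a distinguished free face $p$ on a block $B_0$, together with clashing pairs of blocks $(A_l,A_l')$, $1\le l\le N$. Let $T_l$ be the subtree spanned by $B_0$ and the first $l$ pairs. We call $E_l=T_l\setminus T_{l-1}$ the $l$th \emph{ear}, and set $E_0=T_0=\{B_0\}$. The \emph{feet} of $E_l$ are the blocks of $T_{l-1}$ closest to $A_l$ and to $A_l'$. We also allow a list of at most three \emph{extra} blocks of $T_N$. The block $B_0$, the blocks $A_l,A_l'$, the feet and the extra blocks are called \emph{marked}. These data form a \emph{diagram of order $N$} if:
\begin{enumerate}
\item[(D1)] for each $l$ we have $A_l'\notin T_{l-1}$, and the path from $A_l$ to $A_l'$ meets $T_{l-1}$;
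\item[(D2)] for all but at most one $l$, both feet of $E_l$ lie in $E_{l-1}$;
\item[(D3)] each component left after deleting the marked blocks from $T$ is clash-free.
\end{enumerate}

\begin{lemma}
\label{le:ears}
Under \textup{(H)}, the sum of $(N+1)z^{\|T\|}\prod_{B\text{ marked}}|B|^3$ over all diagrams of all orders $N\ge1$ with a given face $p$ is at most $\eps$.
\end{lemma}

\begin{proof}
By (D1), the ear $E_l$ consists of two disjoint paths that lead from its feet to $A_l$ and $A_l'$. The first is empty if $A_l\in T_{l-1}$. By (D2), each ear contains at most nine marked blocks. There are at most $C^N$ ways to specify which marked blocks coincide, on which paths they lie, and in which order. Fix such a pattern.

All leaves and branch points of $T_N$ are marked. Hence each component in (D3) is a branch at a face of a marked block, or a chain between two consecutive marked blocks. We drop all avoidance constraints between different components and marked blocks. Each chain then contributes $G$ and each branch contributes $u$. A block is a foot at most four times. Each time we have to choose the face where the ear is attached or, if the block is $A_l$ itself, the vertex at which it clashes with $A_l'$. Including these choices and its branches, a marked block $B$ has weight at most $C|B|^7y^{|B|-2}\le Cw(B)$.

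We sum over the ears in the order $E_N,\dots,E_1$. The vertex $x$ of the $l$th clash does not lie on the neck through which $A_l'$ is reached from its foot. The same holds for $A_l$ if $A_l\notin T_{l-1}$. Given the choices at the feet, the sum over $E_l$ is therefore bounded by an expression of the form
\[
CL_a(p',x)\qquad\text{or}\qquad C\sum_xL_a(p',x)L_{b}(p'',x),\qquad a,b\le8.
\]
Both are at most $\eps$ by Lemma~\ref{le:l2}. The final sum over $B_0$ is at most $C$. The total is at most $\sum_{N\ge1}(N+1)(C\eps)^N$.
\end{proof}

\subsection{The expansion for chains}
Let a cluster with a free face $q$ and a set $F$ of its blocks be given. An \emph{$F$-sequence} of length $N\ge0$ consists of non-empty clash-free chains $I_1,\dots,I_N$, concatenated and attached at $q$, such that for each $l$ the last bead of $I_l$ clashes with $I_{l-1}$ and no other bead of $I_l$ does. Here $I_0=F$. For any chain $X$ attached at $q$,
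\begin{equation}
\label{eq:ie}
\one_{\{X\text{ is clash-free and does not clash with }F\}}=\sum_{N\ge0}(-1)^N\sum_{X=I_1\cdots I_NX'}\one_{\{X'\text{ is clash-free}\}},
\end{equation}
where $(I_1,\dots,I_N)$ is required to be an $F$-sequence. Indeed, from the indicator that $X$ is clash-free we must subtract the case that in addition it clashes with $F$. In that case write $X=I_1X'$, with $I_1$ ending at the first bead that clashes with $F$. Then $X$ is clash-free if and only if $I_1$ and $X'$ are clash-free and do not clash with each other. Now \eqref{eq:ie} follows by induction on the number of beads.

A \emph{piece} of order $N$ is a chain $I_0I_1\cdots I_N$, together with this factorization, where $I_0$ is a clash-free bead and $(I_1,\dots,I_N)$ is an $I_0$-sequence. Let $\bPi$ be the formal sum of all pieces with signs $(-1)^N$, and let $\bG$ be the formal sum of all clash-free chains. With concatenation as product, \eqref{eq:ie} yields
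\begin{equation}
\label{eq:renewal}
\bG=1+\bPi\bG.
\end{equation}
The \emph{mass} of a formal sum is the total weight of its terms with entry $p$, ignoring signs.

Write $\bPi=\bPi_{\mathrm{cube}}+\bPi_{\mathrm{err}}$. Here $\bPi_{\mathrm{cube}}$ is the sum of all beads that consist of a cube with arbitrary branches at its four remaining faces, whether or not this creates a clash. Its kernel is $tQ$, where
\[
t=10(d-2)y^4
\]
and the stochastic kernel $Q$ moves from $p$ to a uniform other face of a uniform cube with face $p$. Under (H),
\begin{equation}
\label{eq:err}
\text{the mass of $\bPi_{\mathrm{err}}$, with each term multiplied by $\ell^2$, is at most $\eps$.}
\end{equation}
To see this, note that beads whose spine is not a cube are covered by \eqref{eq:w}, and that terms of $\bPi_{\mathrm{cube}}$ with a clash give diagrams of order one. For a piece of order $N\ge1$, choose clashing blocks $A_l$ in $I_{l-1}$ and $A_l'$ in the last bead of $I_l$. The tree $T_{l-1}$ contains the spine of $I_{l-1}$ and misses $I_l$, which gives (D1). Both feet of $E_l$ lie in $T_{l-1}\cap I_{l-1}\subset E_{l-1}$, which gives (D2). The last spine block of $I_{l-1}$ is a foot, so each component in (D3) lies in a single factor. As extra blocks we take the block carrying the exit and the two spine blocks that arise from expanding $\ell^2$. The piece is determined by the diagram and the exit, so Lemma~\ref{le:ears} applies.

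Let $\Pi$ be the kernel of $\bPi$ and $\varpi$ its row sum. Under (H) we obtain
\begin{equation}
\label{eq:rows}
(1-\Pi)G=1,\qquad(1-\varpi)\chi=1,\qquad|\varpi-t|\le\eps.
\end{equation}

\begin{lemma}
\label{le:boot}
If $d$ is large, then \textup{(H)} holds for all $z<z_c$. At $z=z_c$ we have $\chi=\infty$, $\varpi=1$, $|t-1|\le\eps$ and $|u-5/4|\le\eps$.
\end{lemma}

\begin{proof}
Both quantities in (H) are continuous on $[0,z_c)$, and at $z=0$ they equal $0$ and $1$. So it suffices to show that (H) implies strictly better bounds. As $\varpi<1$, we get $t\le1+\eps$ and hence $2dy^4\le0.21$.

For the second bound, write $Q=\frac45P+\frac15P'$. Here $P'$ moves to the opposite face of the cube, and $P$ is the simple random walk on the graph in which two plaquettes are adjacent if they share an edge and are perpendicular. The symmetries of $\Z^d$ act transitively on the edges of this graph. For a symmetric kernel $A$ invariant under these symmetries, set $\cE_A(f)=\frac12\sum_{p,q}A(p,q)|f(p)-f(q)|^2$. Applying the Cauchy--Schwarz inequality along a uniformly chosen geodesic from $p$ to $q$, and using edge-transitivity, gives
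\[
|\cE_A(f)|\le\cE_P(f)\sum_q|A(p,q)|\operatorname{dist}(p,q)^2.
\]
The entry and exit of a chain are at distance at most $2\ell$. The kernel $\Pi$ is symmetric, since $\hat\Pi=1-\hat G^{-1}$. Using \eqref{eq:err}, \eqref{eq:rows} and $0\le1-P\le2$, we obtain the operator inequalities
\[
1-\Pi\ge(1-\varpi)+\Big(\frac{4t}5-\eps\Big)(1-P)\ge\Big(\frac{1-\varpi}2+\frac{4t}5-\eps\Big)(1-P)\ge\frac13(1-P).
\]
The matrix $\hat P(k)$ has the entry $\cos(k_b/2)\cos(k_e/2)/(2(d-2))\ge0$ between the orientations $\{a,b\}$ and $\{a,e\}$, for distinct $a,b,e$, and its other entries vanish. Bounding its top eigenvalue by its largest row sum gives
\[
\|\hat G(k)\|_2\le C\max_{a,b}\Big(\frac1d\sum_{e\ne a,b}k_e^2\Big)^{-1}.
\]
Form three disjoint families, each of $\lfloor d/219\rfloor$ disjoint groups of $73$ coordinates. One family avoids $a$ and $b$. By Jensen's inequality, $\|\hat G(k)\|_2^{36}$ is at most $C$ times the average over all groups $\Lambda$ of $(\sum_{e\in\Lambda}k_e^2)^{-36}$. This function is integrable in dimension $73$. So the integral in (H) is at most an absolute constant $C_1\ge1$ that does not depend on $C_0$. We take $C_0=2C_1$.

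Since $y\ge z$, it follows that $z_c<\infty$. By monotone convergence, the bounds on $y$ and $u$, Lemma~\ref{le:ears} and \eqref{eq:err} extend to $z=z_c$.

Set $\varphi(y)=\sum_{B\ni p}y^{|B|-1}$. Decomposing a surface with three marked faces at the block that separates them shows that $y''\le\varphi''(y)(y')^3$ holds coefficientwise. The same inequality follows for each Taylor polynomial of $y$. By Lemma~\ref{le:primes}, $\varphi''$ is finite in a neighbourhood of $y(z_c)$. If $y'(z_c)$ were finite, this differential inequality would bound the Taylor polynomials uniformly on an interval extending beyond $z_c$, which is impossible. Hence $\chi(z_c)=\infty$, and \eqref{eq:rows} gives the claims on $\varpi$ and $t$. Finally, removing the first block of a branch and using \eqref{eq:w} and Lemma~\ref{le:ears} gives $|u-1-ut/5|\le\eps$.
\end{proof}

\subsection{The expansion for forks}
A \emph{fork} is a chain with a third distinguished free face. For a formal sum $\mathbf{A}$ of chains, let $\mathbf{A}^\bullet$ be the sum of forks obtained by choosing the third face in all possible ways.

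\begin{lemma}
\label{le:fork}
There is a signed sum $\bPsi$ of forks, invariant under the symmetries of $\Z^d$, such that $\bG^\bullet$ is obtained by attaching a copy of $\bG$ at each of the three distinguished faces of $\bPsi$. Let $\psi$ be the signed total weight of its terms with entry $p$. At $z=z_c$ we have $1/5\le\psi\le C$, and the mass of $\bPsi$ is at most $2\psi$.
\end{lemma}

\begin{proof}
By \eqref{eq:renewal} we have $\bG^\bullet=\bPi^\bullet\bG+\bPi\bG^\bullet$, and so $\bG^\bullet=\bG\bPi^\bullet\bG$. It remains to split off a factor $\bG$ at the third face of $\bPi^\bullet$.

In a term of $\bPi^\bullet$, the third face is the exit of a possibly empty chain $Y$ that is attached to a spine block. Fix the rest $Z$ of the piece, and call $Y$ \emph{admissible} if attaching it to $Z$ gives a piece. Two kinds of conditions are involved. First, $Y$ must be clash-free and must not clash with a certain set $F_0$ of blocks of $Z$. Second, the last bead of each $I_l$ must clash with $I_{l-1}$, and this is preserved when $Y$ is extended. Write $Y=Y'X$, where $Y'$ is the shortest admissible initial sequence of beads. For such a minimal $Y'$, the chain $Y'X$ is admissible if and only if $X$ is clash-free and does not clash with $F=F_0\cup Y'$. We apply \eqref{eq:ie} to $X$. This gives the required factorization, where $\bPsi$ is the sum over all $Z$, all minimal $Y'$ and all $F$-sequences $I_1',\dots,I_{N'}'$, with sign $(-1)^{N+N'}$. Here $N$ is the order of the piece.

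The terms with $N=N'=0$ are the clash-free beads with a third face on their spine block. They are positive, and their mass at $z_c$ is at most $C$. Bare cubes alone contribute $40(d-2)z_c^4=4t/u^4\ge1/4-\eps$.

We claim that the other terms have mass at most $\eps$. Choose $N$ clashing pairs for the piece formed by $Z$ and $Y'$ as in the proof of \eqref{eq:err}, and then $N'$ pairs for the $F$-sequence in the same manner. Let $B_*$ be the block carrying the face at which the $F$-sequence is attached. Then $B_*\in T_N$. This is clear if $Y'$ is empty. Otherwise, by minimality, one of the required clashes is lost when the last bead of $Y'$ is removed. So one of the chosen blocks lies in this bead, and the path to it from $B_0$ contains $B_*$.

It follows that (D1) holds for the ear $E_{N+1}$ if $N'\ge1$, and that $B_*$ is one of its feet. This ear is the exception allowed in (D2). All other conditions are checked as before. We take the blocks carrying the exit and the third face as extra blocks. A term of $\bPsi$ is determined by its diagram, these two faces and $N$. So the claim follows from Lemma~\ref{le:ears}.
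\end{proof}

\section{Proofs of Theorems~\ref{te:count} and \ref{te:limit}}
\label{sec:proofs}

From now on constants may depend on $d$. All sizes are even, so we regard $\chi,\varpi,\psi$ and $t$ as power series in $\zeta=(z/z_c)^2$. The coefficient $f_m=[\zeta^m]f$ corresponds to the area $n=2m+2$. Let $\cA$ be the Banach algebra of series with $\|f\|=\sum_m|f_m|<\infty$. It contains $\varpi$, $\psi$ and $t$.

\subsection{Counting surfaces}
Lemma~\ref{le:fork} gives $2\zeta\chi'(\zeta)=\psi\chi^3$. The series $\chi^{-2}=(1-\varpi)^2$ vanishes at $\zeta=1$, so integration yields
\begin{equation}
\label{eq:U}
\chi^{-2}=\sum_{m\ge1}\frac{\psi_m}m(1-\zeta^m)=(1-\zeta)U(\zeta),\qquad U_j=\sum_{m>j}\frac{\psi_m}m.
\end{equation}
In particular $U\in\cA$, $jU_j\to0$ and $U(1)=\psi(1)>0$.

Trees of cubes have size divisible by four, so $\zeta=-1$ is nearly a singularity of $\chi$. To exclude further singularities we use local modifications, in the spirit of Kesten's proof of the ratio limit theorem for self-avoiding walks \cite{Ke}.

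\begin{lemma}
\label{le:aper}
The series $U$ has no zero in the closed unit disc.
\end{lemma}

\begin{proof}
There is none in the open disc, where $\chi$ is finite. Suppose that $U(\zeta_0)=0$ with $|\zeta_0|=1$, so that $\zeta_0\ne1$. By \eqref{eq:U}, $|\chi(\rho\zeta_0)|^{-2}\le\|\psi\|(1-\rho)$ and $\chi(\rho)^{-2}\sim\psi(1)(1-\rho)$ as $\rho\uparrow1$. Let $X$ be a clash-free chain with entry $p$, drawn with probability proportional to $z^{\|X\|}$, where $z=z_c\sqrt\rho$. Then
\begin{equation}
\label{eq:bias}
\liminf_{\rho\uparrow1}\big|\Ex{\zeta_0^{\|X\|/2}}\big|=\liminf_{\rho\uparrow1}\frac{|\chi(\rho\zeta_0)|}{\chi(\rho)}\ge2^{-1/2}.
\end{equation}
Note that $\|X\|\to\infty$ in probability, because $\chi(1)=\infty$.

Call a face $q$ of a surface \emph{open} if it is a face of a box that shares only the vertices of $q$ with the surface. Both a box and a cube can be attached at an open face. For $x\notin V(p)$, decompose $X$ at the block closest to $p$ that contains $x$, and at the last spine block on the way there. This shows that $x$ is a vertex of $X$ with probability at most an absolute constant times $L_0(p,x)+L_1(p,x)$. By Lemma~\ref{le:l2}, the entry fails to be open with probability at most $\eps$. Up to lattice symmetries, the entry is a uniform face of the surface. So with probability at least $1-\eps-o(1)$, at least half of the faces of $X$ are open.

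Independently of $X$, give the plaquettes i.i.d.\ uniform labels. Let $\cS$ be the set of plaquettes whose label is minimal among those with centre within distance $10$. The events $\{q\in\cS\}$ have a fixed positive probability and a finite range of dependence. Hence, on the event above, the number of open faces in $\cS$ tends to infinity in probability.

Obtain $X^\circ$ from $X$ by deleting every leaf block that is a cube or a box, has its neck in $\cS$, and carries neither the entry nor the exit. A cube or box has at most one face in $\cS$, so the deletion creates no new such leaves. Cubes and boxes at different plaquettes of $\cS$ are disjoint. Consequently, given $\cS$ and $X^\circ$, the chain $X$ is obtained by independent choices at the faces of $X^\circ$ in $\cS$ other than the entry and exit. At each of them we attach nothing, or a cube or box that does not clash with $X^\circ$, with probability proportional to the weight. Faces in $\cS$ that are open in $X$ are open faces of $X^\circ$. At each of these, the contribution to $\|X\|/2$ takes the values $0$, $2$ and $7$ with probabilities bounded away from zero. Its generating function at $\zeta_0$ thus has modulus bounded away from one. It follows that $\limsup|\Ex{\zeta_0^{\|X\|/2}}|\le\eps$, which contradicts \eqref{eq:bias}.
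\end{proof}

\begin{lemma}
\label{le:coeff}
With $\beta=\psi(1)^{-1/2}$ we have $\chi_m\sim\beta(\pi m)^{-1/2}$. For $f\in\cA$ and integers $a\ge2$,
\begin{equation}
\label{eq:asy}
[\zeta^m]f\chi^a=\big(f(1)\beta^a/\Gamma(a/2)+o(1)\big)m^{a/2-1}.
\end{equation}
Moreover, with a constant $C$ depending only on $d$,
\begin{equation}
\label{eq:dom}
|[\zeta^m]f\chi^a|\le\|f\|C^ae^{2L}(m/L)^{a/2-1}\qquad\text{for }1\le L\le m/2.
\end{equation}
\end{lemma}

\begin{proof}
The series $f\in\cA$ with $jf_j\to0$ form a Banach algebra with norm $\|f\|+\sup_jj|f_j|$. Polynomials are dense in it and $\zeta$ has spectral radius one, so its characters are the evaluations at points of the closed disc. By Lemma~\ref{le:aper}, the series $U(\rho\zeta)$, $0\le\rho\le1$, form a continuous path of invertible elements from $1$ to $U$. Hence $U$ has a logarithm, and $v=U^{-1/2}$ belongs to this algebra.

Now $\chi_m=\sum_jv_jb_{m-j}$ with $b_m=[\zeta^m](1-\zeta)^{-1/2}\sim(\pi m)^{-1/2}$. The terms with $j\le m/2$ contribute $(\beta+o(1))b_m$ by dominated convergence. The others contribute $o(1/m)\,O(m^{1/2})$. This proves the first claim. Equation~\eqref{eq:asy} follows by convolution and dominated convergence.

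For \eqref{eq:dom}, use $\chi_m\le Cb_m$. The coefficients of $(1-\zeta)^{-a/2}$ are non-decreasing, so the $m$th is at most $\rho^{-m}(1-\rho)^{1-a/2}$ for any $0<\rho<1$. Take $\rho=1-L/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:count}]
We have $\chi_m=n(n-1)s_nz_c^{n-2}/\binom d2$, which gives the asymptotics of $s_n$ with $\mu_d=1/z_c$. At the critical point, $\mu_d^4=u^4/y^4=10(d-2)u^4/t$. By Lemma~\ref{le:boot} this is asymptotic to $10(5/4)^4d=3125d/128$.

Let $\xx=\ce(q)-\ce(p)$ be the displacement of a chain from $p$ to $q$. It satisfies $|\xx|\le\ell$. The point reflection in $\ce(p)$ is a lattice symmetry that fixes $p$. Hence, coefficientwise,
\begin{equation}
\label{eq:centred}
\sum_qG(p,q)\,\xx=\sum_q\Pi(p,q)\,\xx=0.
\end{equation}
By \eqref{eq:err}, the series $\sigma=\sum_q\Pi(p,q)|\xx|^2$ belongs to $\cA$ and satisfies $|\sigma(1)-3/5|\le\eps$. Equations~\eqref{eq:renewal} and \eqref{eq:centred} give $\sum_qG(p,q)|\xx|^2=\sigma\chi^2$. Therefore
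\[
\Ex{\mathrm{R}(\bS_n)^2}=\frac{n-1}{2n}\,\frac{[\zeta^m]\sigma\chi^2}{\chi_m}\sim\frac12\sigma(1)\beta\sqrt{\pi m}.\qedhere
\]
\end{proof}

\subsection{Distances along a chain}
Root a cluster at a vertex of its entry. Let $h$ be the distance from the root in the abstract quadrangulation from the proof of Lemma~\ref{le:bij}. For a free face or neck $q$, let $h(q)$ be the minimum of $h$ on $V(q)$. The \emph{state} of $q$ is the pair formed by $q$ and the function $h-h(q)$ on $V(q)$, up to translation. The quadrangulation is bipartite, so $h$ changes by exactly one along each edge. We let $\Omega$ be the finite set of all pairs of this kind, six for each orientation.

By bipartiteness, the boundary of a neck contains a geodesic between any two of its vertices. So if a chain is part of a larger cluster, the state of its entry and its spine determine the state of its exit and the increment $\hh=h(\text{exit})-h(\text{entry})\in[0,\ell]$.

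For $\theta=(s,\xi)\in\R\times\R^d$ we define $\Omega\times\Omega$ matrices $G_\theta$ and $\Pi_\theta$ of power series. They sum the weights of the terms of $\bG$ and $\bPi$, multiplied by $e^{\mathrm{i}s\hh+\mathrm{i}\xi\cdot\xx}$, according to the states of the entry and exit. Then $G_\theta=(1-\Pi_\theta)^{-1}$. The norm of a matrix over $\cA$ is the largest row sum of the norms of its entries. Below, $\one$ is the constant column vector.

\begin{lemma}
\label{le:matrix}
There are a row vector $\nu$ and a matrix $R$ over $\cA$ such that $\nu\one=1$ and
\[
G_0=\chi\,\one\nu+R.
\]
Fix $(s,\xi)$ and set $\Delta_m=\Pi_{(sm^{-1/2},\,\xi m^{-1/4})}-\Pi_0$. Then $\|\Delta_m\|\to0$, and $\sqrt m\,\Delta_m\one$ converges in norm to a vector $\eta$ with
\[
(\nu\eta)(1)=\mathrm{i}\alpha s-\frac{\sigma(1)}{2d}|\xi|^2.
\]
Here $\alpha>0$ depends only on $d$.
\end{lemma}

\begin{proof}
By \eqref{eq:err}, $\|\Pi_0-t\tilde Q\|\le\eps$, where $\tilde Q$ is the stochastic matrix induced by $Q$ on $\Omega$. Also $\|t\|\le1+\eps$. Consider two steps of $\tilde Q$. With probability $\frac45\cdot\frac25$, the first leads to a perpendicular plaquette, extending in a new signed direction $e$, and the second passes through an edge parallel to $e$ into a new signed direction $e'$. The resulting plaquette is spanned by $e$ and $e'$, and $h$ increases along both vectors. The law of $(e,e')$ is within $O(1/d)$ of a law that does not depend on the initial state. So any two rows of $\tilde Q^2$ have overlap at least $1/4$. Hence $\tilde Q$ has a unique stationary distribution $\varrho$, and $J=\one\varrho$ satisfies $\|\tilde Q^{10}-J\|\le2(3/4)^5<1/2$.

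It follows that $\Pi^\perp=(1-J)\Pi_0$ satisfies $\|(\Pi^\perp)^{10}\|<1$ for large $d$. Since $\Pi_0\one=\varpi\one$, we have $\Pi^\perp J=0$. Set $R=(1-J)G_0$. Multiplying $G_0=1+\Pi_0G_0$ on the left by $1-J$ and by $\varrho$ gives
\[
R=(1-\Pi^\perp)^{-1}(1-J),\qquad\varrho G_0=\chi\nu\quad\text{with}\quad\nu=\varrho+\varrho\Pi_0R.
\]
This proves the decomposition, and $R\one=0$ gives $\nu\one=1$. The norm of $R$ is bounded uniformly in $d$, and $\varrho\tilde QR=\varrho R=0$. Hence $\|\nu-\varrho\|\le\eps$.

In $\Delta_m\one$, the term linear in $\xi$ vanishes by \eqref{eq:centred}. Taylor's formula, \eqref{eq:err} and dominated convergence now give both limits, with $\eta$ the signed sum of the weights of pieces multiplied by $\mathrm{i}s\hh-(\xi\cdot\xx)^2/2$. The vector $\nu$ is invariant under lattice symmetries, so the quadratic part of $(\nu\eta)(1)$ is isotropic and has the stated form. A step to the opposite face of a cube has $\hh=1$. So the coefficient $\alpha$ of $\mathrm{i}s$ is at least $1/5-\eps$.
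\end{proof}

\subsection{The scaling limits}

\begin{proof}[Proof of Theorem~\ref{te:limit}]
Fix $k\ge3$ and set $r=2k-3$. Let $q_1,\dots,q_k$ be independent uniform faces of $\bS_n$. They are distinct with probability tending to one. We condition on $q_1=p$, and root the surface at a fixed vertex of $p$ and its tree of blocks at the block carrying $p$. Attach each $q_i$ as a leaf to its block, take the subtree spanned by these leaves, and suppress nodes of degree two. We call the result the \emph{reduced tree}. Represent each of its inner nodes by the face through which that block is entered from $p$. For an edge $e$, let $\hh_e$ and $\xx_e$ be the increments of $h$ and $\ce$ along $e$. We establish the following claims.
\begin{enumerate}[(1)]
\item Let $\mathbf{F}_k$ be the formal sum of all surfaces with $k$ distinct distinguished faces, the first being $p$. Let $\mathbf{M}_k$ be the sum over all binary trees with $k$ labelled leaves, with $\bG$ substituted for each edge and $\bPsi$ for each inner node. The part of $\mathbf{F}_k-\mathbf{M}_k$ of size $2m$ has mass $o(m^{r/2-1})$ at $z_c$.
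\item The reduced tree with edge lengths $\hh_e/(\alpha\beta\sqrt n)$ converges in distribution to $\CRT_k$. Jointly, the vectors $n^{-1/4}\xx_e$ converge to conditionally independent centred Gaussian vectors with covariance matrices $\beta\sigma(1)d^{-1}l_e\,\mathrm{Id}$.
\item With probability tending to one, all blocks have area at most $C\log n$.
\item Fix $0<\delta<1/8$. Call a block \emph{heavy} if the cluster formed by it and its descendants has size greater than $\delta n$. The largest distance from a vertex to the union of the heavy blocks has expectation at most $C\delta^{1/4}\sqrt n$.
\end{enumerate}

\emph{Claim (1).} For $k=3$ the difference vanishes by Lemma~\ref{le:fork}. We pass from $k$ to $k+1$ by distinguishing one more free face. This multiplies the mass of the previous error by at most $n$. If the new face lies on an edge of $\mathbf{M}_k$, we apply Lemma~\ref{le:fork} to that edge. These terms add up to $\mathbf{M}_{k+1}$, and the construction specifies how each $\bPsi$ is oriented. It remains to consider a new face in one of the forks. Let $\bar\psi\in\cA$ be the mass series of $\bPsi$. By \eqref{eq:dom}, these terms have mass at most $Cm^{r/2-1}\sum_{j\le m}j\bar\psi_j=o(m^{r/2})$, as required.

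\emph{Claim (2).} Fix a binary tree and parameters $(s_e,\xi_e)$. We sum
\[
\prod_e\exp\big(\mathrm{i}s_em^{-1/2}\hh_e+\mathrm{i}m^{-1/4}\xi_e\cdot\xx_e\big)
\]
against the weights at $z_c$ of those terms of $\mathbf{F}_k$ that have size $2m$ and this reduced tree. By (1) we may use $\mathbf{M}_k$ instead. We may also replace $\hh_e$ and $\xx_e$ by the increments along the chain substituted for $e$. Indeed, they differ by at most a constant times the total size of the forks. The resulting error is at most $[\zeta^m]f\chi^r$ for a series $f$, depending on $m$, whose norm tends to zero by dominated convergence. This is $o(m^{r/2-1})$ by \eqref{eq:dom}.

We are left with the $m$th coefficient of a finite sum over states. Each inner node contributes an array over $\cA$, indexed by three states, whose sum over the two outgoing states is $\psi$. Each edge $e$ contributes the matrix
\[
\sum_{j_e\ge0}G_0(\Delta_{m,e}G_0)^{j_e},\qquad\text{where}\quad\Delta_{m,e}G_0=\frac{\chi}{\sqrt m}\big(\eta_e\nu+o(1)\big)+o(1)
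\]
by Lemma~\ref{le:matrix}, with both error terms tending to zero in norm. Set $j=\sum_ej_e$. By \eqref{eq:dom}, the term indexed by $(j_e)$ contributes at most $C_Lm^{r/2-1}(CL^{-1/2}+o(1))^j$ in absolute value, where $C$ does not depend on $L$. For a large fixed $L$ this is summable, so we may pass to the limit term by term.

For fixed $(j_e)$, the leading contribution arises from replacing every $G_0$ by $\chi\one\nu$. It equals
\[
m^{-j/2}[\zeta^m]\,\psi^{k-2}\chi^{r+j}\prod_e(\nu\eta_e)^{j_e}=m^{r/2-1}\Big(\frac{\psi(1)^{k-2}\beta^{r+j}}{\Gamma((r+j)/2)}\prod_e(\nu\eta_e)(1)^{j_e}+o(1)\Big)
\]
by \eqref{eq:asy}. The other contributions are $o(m^{r/2-1})$ by \eqref{eq:dom}. Setting all parameters to zero shows that the reduced tree is asymptotically uniform among binary trees. By \eqref{eq:crt}, the characteristic function given the shape converges to
\[
\mathbb{E}\Big[\exp\Big(\sqrt2\beta\sum_el_e\Big(\mathrm{i}\alpha s_e-\frac{\sigma(1)}{2d}|\xi_e|^2\Big)\Big)\Big].
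\]
As $n\sim2m$, this proves (2).

\emph{Claim (3).} All weights are now taken at $z_c$. By Lemma~\ref{le:coeff}, the surfaces with area $n$ and face $p$ have total weight of order $n^{-3/2}$. Decompose a surface with a distinguished block into the chain leading to this block, the block, and its branches. This bounds the expected number of blocks with area at least $L$ by
\[
Cn^{3/2}\sum_{j\le m}\chi_j\sum_{B\ni p,\ |B|\ge L}y^{|B|-2}\le Cn^2(22/23)^{L/4}.
\]

\emph{Claim (4).} Let $M\le\delta n$ be a power of two. Consider the blocks that together with their descendants have size in $[M,2M)$. None of them has two children of this kind, so they form disjoint descending paths. Let $D_M$ be the largest sum of areas along one of these paths. Then $D_M^4$ is at most a constant times the sum of $\prod_{i}|B_i|^4$ over all descending sequences $B_1,\dots,B_a$ of $a\le4$ distinct blocks on a common path.

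We decompose the surface at these blocks. The chain from $p$ to $B_1$ has size at least $n-2-2M$, and its size is determined by the other parts. So it contributes at most $Cn^{-1/2}$. Each of the $a-1$ chains between consecutive blocks has size less than $2M$ and contributes at most $C\sqrt M$. Each of $B_1,\dots,B_{a-1}$, with its side branches, contributes at most $C$ by \eqref{eq:w}. The block $B_a$ with its branches has size at least $M$. So either $|B_a|\ge M/2$, or one of the branches has size at least $M/(2|B_a|)$. Branches of size at least $L$ have total weight at most $CL^{-1/2}$. By \eqref{eq:w}, this last part therefore contributes at most $CM^{-1/2}$. Altogether,
\[
\Ex{D_M^4}\le Cn^{3/2}\,n^{-1/2}\,M^{3/2}\,M^{-1/2}=CnM.
\]
The diameter of a block is at most its area. So every vertex lies within distance $\sum_MD_M$ of a heavy block. Summing $\Ex{D_M}\le C(nM)^{1/4}$ over $M$ proves (4).

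\emph{Conclusion.} Set $\kappa=1/(\alpha\beta)$ and $\kappa'=(d/(\beta\sigma(1)))^{1/2}$. By (2), for every $k$ the rescaled positions of $q_2,\dots,q_k$ relative to $q_1$ converge jointly to $k-1$ conditionally independent samples from the ISE. Thus all moment measures of the rescaled area measure converge, which proves the second statement of the theorem.

For the first statement, let $V_k$ be the set of vertices of the blocks on the paths from $q_1$ to $q_2,\dots,q_k$. Let $x,x'$ be vertices of two blocks with last common ancestor $B$. Every path between two of the points $x$, $x'$ and the root meets $V(B)$. Hence
\[
d_{\bS_n}(x,x')=h(x)+h(x')-2\min_{V(B)}h+O(|B|).
\]
Along a descending path of blocks, the minimum of $h$ is non-decreasing, with steps bounded by the largest area of a block. By (3), the Gromov--Hausdorff distance between $(V_k,d_{\bS_n})$ and the reduced tree with edge lengths $\hh_e$ is therefore $O(\log n)$ with probability tending to one. So $(V_k,\kappa n^{-1/2}d_{\bS_n})$ converges in distribution to $\CRT_k$ by (2).

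There are at most $1/\delta$ heavy blocks without a heavy child. Each of them, together with its descendants, carries at least $\delta n$ faces of $\bS_n$. Hence $V_k$ contains the vertices of all heavy blocks with probability at least $1-\delta^{-1}(1-\delta)^{k-1}$. By (4), for any $b>0$ the Hausdorff distance between $V_k$ and $V(\bS_n)$ exceeds $b\sqrt n$ with probability at most
\[
C\delta^{1/4}b^{-1}+\delta^{-1}(1-\delta)^{k-1}.
\]
We let $n\to\infty$, then $k\to\infty$, and then $\delta\to0$. Since $\CRT_k$ converges to $\CRT$, this completes the proof.
\end{proof}

\end{document}
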